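\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gen}{gen}

\title{Minimax Levels and Quantum Limits\\ for Generic Metrics on Closed Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the distribution in phase space of the solutions of
\[
-\Delta_g\phi=\lambda\phi,\qquad \lambda\to\infty,
\]
on a closed surface whose geodesic flow need not be ergodic. On the sphere, the projective plane, the torus and the Klein bottle, we prove that the Liouville measure is a quantum limit for a $C^\infty$-generic metric. On the other closed surfaces the same is true, with the possible exception of metrics that have no conjugate points and zero Liouville entropy. The proof has two parts. A symmetric minimax problem with a nonlocal interaction of finite rank produces eigenfunctions whose mass spreads evenly over the surface. We then show that, for a generic metric with conjugate points, an even distribution invariant under the geodesic flow is determined by its projection to the surface. For these metrics, every quantum limit of real eigenfunctions is therefore determined by the limit of their squares.
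\end{abstract}

\section{Introduction}

This paper concerns the real solutions of the eigenvalue problem
\begin{equation}
-\Delta_g\phi=\lambda\phi\quad\text{on }M,\qquad \int_M\phi^2\,dm_g=1,
\label{eq:eigen}
\end{equation}
where $M$ is a closed connected surface, $g$ is a smooth Riemannian metric, and $m_g$ is the area measure normalized to have mass one. We identify the unit cotangent bundle with the unit tangent bundle $\pi:SM\to M$. The normalized Liouville measure on $SM$ is denoted by $L_g$. A measure or distribution on $SM$ is called \emph{invariant} if it is preserved by the geodesic flow, and \emph{even} if it is preserved by $v\mapsto-v$.

A probability measure $\mu$ on $SM$ is a \emph{quantum limit} if there are solutions $(\lambda_j,\phi_j)$ of \eqref{eq:eigen} with $\lambda_j\to\infty$ and
\begin{equation}
\langle A\phi_j,\phi_j\rangle_{L^2(m_g)}\longrightarrow\int_{SM}\sigma_A\,d\mu
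\label{eq:limit}
\end{equation}
for every classical pseudodifferential operator $A$ of order zero, with principal symbol $\sigma_A$. We recall three standard facts \cite{Zelditch2010,Zworski2012}.
\begin{enumerate}
\item[(i)] Every sequence of solutions with $\lambda_j\to\infty$ has a subsequence satisfying \eqref{eq:limit} for some $\mu$.
\item[(ii)] The measure $\mu$ is invariant. It is even, because the $\phi_j$ are real.
\item[(iii)] The projection $\pi_*\mu$ is the weak limit of $\phi_j^2\,m_g$.
\end{enumerate}
To determine the set of quantum limits is a basic problem of the subject \cite{Zelditch2010}. A first question is whether this set contains $L_g$.

If the geodesic flow is ergodic, the answer is positive by the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Shnirelman1974,Zelditch1987,CdV1985}. It is also positive on the round sphere \cite{Zelditch1992}, where one can choose the $\phi_j$ in large eigenspaces. Neither mechanism applies to a general metric. The spectrum is generically simple \cite{Uhlenbeck1976}, and KAM tori prevent ergodicity on open sets of metrics, for instance near a flat torus. In the KAM regime, Gomes \cite{Gomes2018} showed that quantum ergodicity typically fails, and Gomes and Hassell \cite{GomesHassell2022} found limits that charge single invariant tori. Positive results without ergodicity include equidistribution on parts of phase space \cite{Riviere2013}, equidistribution in position for rational polygons \cite{MarklofRudnick2012}, and equidistribution after a nonlocal perturbation of the operator \cite{ChatterjeeGalkowski2018}. As far as we know, it has remained open on every closed surface whether $L_g$ is a quantum limit for a generic metric.

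We answer this question for all surfaces with $\chi(M)\geq0$, and for the other surfaces outside one class of metrics, of which we know no example. Let $\mathcal M$ be the space of smooth metrics on $M$ with the $C^\infty$ topology, and put
\begin{equation}
\begin{aligned}
\mathcal C&=\{g\in\mathcal M:\text{some geodesic of $g$ has a pair of conjugate points}\},\\
\mathcal P&=\{g\in\mathcal M:\text{the geodesic flow has an ergodic component of positive $L_g$-measure}\}.
\end{aligned}
\label{eq:classes}
\end{equation}
The set $\mathcal C$ is open.

\begin{theorem}
\label{thm:main}
There is a residual set $\mathcal R\subset\mathcal M$ such that $L_g$ is a quantum limit for every $g\in\mathcal R\cap(\mathcal C\cup\mathcal P)$. In particular, if $\chi(M)\geq0$, the metrics for which $L_g$ is a quantum limit form a residual subset of $\mathcal M$.
\end{theorem}

\begin{remark}
\label{rem:exception}
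Suppose $\chi(M)<0$. A metric with positive Liouville entropy belongs to $\mathcal P$ by Pesin's theory \cite{Pesin1977}. Hence a metric outside $\mathcal C\cup\mathcal P$ has no conjugate points and zero Liouville entropy. We do not know whether such metrics exist, and we have not proved that they form a meager subset of $\mathcal M$. Theorem~\ref{thm:main} says nothing about them. They are nowhere dense in the $C^2$ topology, since the $C^2$ interior of $\mathcal M\setminus\mathcal C$ consists of Anosov metrics \cite{Ruggiero1991}.
\end{remark}

\begin{remark}
Genericity cannot be dropped. On a flat torus with bounded eigenvalue multiplicities, each quantum limit is carried by finitely many directions, so $L_g$ does not occur. Theorem~\ref{thm:main} applies to a generic nearby metric, although its flow is not ergodic. The sequence of eigenfunctions that we obtain may be very sparse.
\end{remark}

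The passage from the surface to phase space rests on the following theorem, which concerns all invariant distributions.

\begin{theorem}
\label{thm:projection}
There is a residual set $\mathcal R_1\subset\mathcal M$ with the following property. If $g\in\mathcal R_1\cap\mathcal C$ and $\nu$ is an even invariant distribution on $SM$, then
\begin{equation}
\pi_*\nu=0\quad\Longrightarrow\quad\nu=0.
\label{eq:injective}
\end{equation}
Consequently, for such $g$, a sequence of solutions of \eqref{eq:eigen} with $\lambda_j\to\infty$ has a limit in the sense of \eqref{eq:limit} as soon as $\phi_j^2\,m_g$ converges weakly. This limit is $L_g$ if and only if $\phi_j^2\,m_g\rightharpoonup m_g$.
\end{theorem}

\begin{remark}
The restriction to $\mathcal C$ is needed. Implication \eqref{eq:injective} fails on a flat torus. It also fails on an oriented surface of negative curvature, where holomorphic quadratic differentials extend to invariant distributions \cite{PSU2014}.
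\end{remark}

The closest earlier work on Theorem~\ref{thm:projection} is the following. We use the vertical Fourier analysis of Guillemin and Kazhdan \cite{GuilleminKazhdan1980}. Invariant distributions without negative modes were studied by Bohr, Lefeuvre and Paternain \cite{BLP2024}, and the idea of restricting their wave front sets through the twist of the geodesic flow is taken from there. Invariant measures with uniform projection on surfaces and billiards, and their relation to eigenfunctions, are the subject of a recent paper of Han \cite{Han2026}. We claim no priority for the two cases that need no perturbation, namely the sphere (Remark~\ref{rem:sphere}) and the class $\mathcal P$ (Proposition~\ref{prop:component}). The new step is the perturbation argument of Section~\ref{sec:generic}.

The idea of deriving generic equidistribution from a Weyl law is due to Marques, Neves and Song \cite{MNS2019}, and was carried over to Reeb orbits by Irie \cite{Irie2021}. Their arguments equidistribute averages over many objects. Likewise, extremizing an eigenvalue in a conformal class controls a sum of squares of eigenfunctions \cite{ElSoufiIlias2008}. To control a single eigenfunction, we let the conformal factor depend on the unknown function and apply Struwe's monotonicity method \cite{Struwe2008}.

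Sections~\ref{sec:modes} and~\ref{sec:regularity} prove unique continuation and regularity for invariant distributions with only positive modes. Section~\ref{sec:generic} proves Theorem~\ref{thm:projection}. Section~\ref{sec:minimax} treats the minimax problem and is independent of the preceding three sections. Theorem~\ref{thm:main} is proved in Section~\ref{sec:simple}.

\section{Vertical Fourier modes and unique continuation}
\label{sec:modes}

Let $N=M$ if $M$ is orientable, and let $N$ be the orientation double cover otherwise. Fix an orientation of $N$. Metrics, functions and distributions are lifted to $N$ or $SN$ without change of notation. We regard distributions on $SN$ as generalized functions. The bilinear pairing $\langle\cdot,\cdot\rangle$ is taken with respect to the Liouville measure.

Let $X$ be the geodesic vector field, let $V$ generate the rotation of the fibers, and set $H=[V,X]$. Then $X,H,V$ is a frame and $[X,H]=KV$, where $K$ is the Gauss curvature. In an isothermal chart with $g=e^{2\varrho}|dz|^2$ and angle variable $\theta$,
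\begin{equation}
X=e^{-\varrho}\Bigl(\cos\theta\,\partial_1+\sin\theta\,\partial_2
+(\cos\theta\,\partial_2\varrho-\sin\theta\,\partial_1\varrho)\,\partial_\theta\Bigr),
\qquad V=\partial_\theta.
\label{eq:X}
\end{equation}
Thus $X=\eta_++\eta_-$, where the complex vector fields $\eta_\pm=\frac12(X\mp iH)$ satisfy
\begin{equation}
\begin{aligned}
\eta_+(he^{ik\theta})&=e^{(k-1)\varrho}\,\partial(he^{-k\varrho})\,e^{i(k+1)\theta},\\
\eta_-(he^{ik\theta})&=e^{-(k+1)\varrho}\,\bar\partial(he^{k\varrho})\,e^{i(k-1)\theta}
\end{aligned}
\label{eq:eta}
\end{equation}
for $h=h(z)$; see \cite{GuilleminKazhdan1980}. We define Sobolev norms by a rotation invariant metric on $SN$. Every $b\in H^{-s}(SN)$ is then the orthogonal sum of its modes $b_k$, which satisfy $Vb_k=ikb_k$. The equation $Xb=0$ is equivalent to
\begin{equation}
\eta_+b_k+\eta_-b_{k+2}=0,\qquad k\in\mathbb Z.
\label{eq:recursion}
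\end{equation}
Set
\begin{equation}
\mathcal H(g)=\{b\in\mathcal D'(SN):Xb=0,\ b_k=0\text{ for all }k\leq0\}.
\label{eq:H}
\end{equation}

\begin{lemma}
\label{lem:continuation}
Let $b\in\mathcal H(g)$. Then $b=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] The distribution $b$ is constant on a nonempty open subset of $SN$.
\item[(b)] The distribution $b$ belongs to $L^\infty(SN)$ and is constant on a set of positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $b\neq0$, and let $b_k$ be its lowest nonzero mode. By \eqref{eq:recursion}, $\eta_-b_k=0$. By \eqref{eq:eta}, $b_k$ has the local form $q(z)e^{-k\varrho}e^{ik\theta}$ with $q$ holomorphic. Since $N$ is compact and connected, $b_k$ vanishes over only finitely many points of $N$.

We use the uniqueness theorem of F.\ and M.\ Riesz \cite[Theorem~17.18]{Rudin1987}. It implies that a bounded function on the circle with only positive modes is zero if it is constant on a set of positive measure.

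In case (b), this theorem and Fubini's theorem show that $b$ vanishes on the fibers over a set of positive area. So does $b_k$, which is a contradiction.

In case (a), $b$ is constant on a product $D\times I$ in a chart, where $I$ is an arc. Integrate $b$ against any $f\in C_c^\infty(D)$ and mollify in $\theta$. The result is a smooth function on the circle with only positive modes, and it is constant on an arc. It is therefore zero. Hence $b$ vanishes over $D$, and we have the same contradiction.
\end{proof}

\begin{lemma}
\label{lem:reduction}
If $\mathcal H(g)=\{0\}$, then \eqref{eq:injective} holds for every even invariant distribution $\nu$.
\end{lemma}

\begin{proof}
Lift $\nu$ to $SN$. Its odd modes vanish because it is even, and $\nu_0=0$ because $\pi_*\nu=0$. Hence $b=\sum_{k>0}\nu_k$ satisfies \eqref{eq:recursion}. So $b\in\mathcal H(g)$, and $b=0$. The same argument for $\overline\nu$ removes the negative modes.
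\end{proof}

\begin{remark}
\label{rem:sphere}
The local functions $q$ in the proof of Lemma~\ref{lem:continuation} define a holomorphic differential $q\,dz^k$ with $k\geq1$. The sphere has no nonzero differential of this kind. Thus $\mathcal H(g)=\{0\}$ for every metric on the sphere or the projective plane.
\end{remark}

\begin{proposition}
\label{prop:component}
Let $g\in\mathcal P$. If $\mu$ is an even invariant probability measure with $\pi_*\mu=m_g$, then $\mu=L_g$.
\end{proposition}

\begin{proof}
Let $f_k$ be the modes of the generalized density of $\mu$, lifted to $SN$. Then $f_0=1$, the odd modes vanish, and $f_{-k}=\overline{f_k}$. By \eqref{eq:recursion}, $\eta_-f_2=0$. By \eqref{eq:eta}, \eqref{eq:recursion} and the ellipticity of $\bar\partial$, all $f_k$ are smooth.

Over almost every point, the $f_k$ are the modes of a probability measure on the fiber. Hence $|f_k|\leq1$, and the Herglotz function
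\[
F(v,\zeta)=1+2\sum_{k\geq2}f_k(v)\zeta^k,\qquad|\zeta|<1,
\]
has nonnegative real part. By continuity, this holds for every $v$. Therefore
\[
B(v,\zeta)=\frac{F(v,\zeta)-1}{F(v,\zeta)+1}=\sum_{k\geq2}b_k(v)\zeta^k
\]
satisfies $|B|\leq1$. Each $b_k$ is a linear combination of products $f_{k_1}\cdots f_{k_n}$ with $k_1+\dots+k_n=k$, so $b_k$ is smooth and $Vb_k=ikb_k$.

The operator $\zeta\eta_++\zeta^{-1}\eta_-$ is a derivation of the ring of formal Laurent series with coefficients in $C^\infty(SN)$. It annihilates $F$ by \eqref{eq:recursion}, and hence it annihilates $B$. This says that the $b_k$ satisfy \eqref{eq:recursion}. Letting $\zeta\uparrow1$ along the real axis, we obtain $b=\sum b_k\in\mathcal H(g)$ with $|b|\leq1$.

An ergodic component of positive measure in $SM$ lifts to at most two ergodic components in $SN$. The invariant function $b$ is constant on each of them. Lemma~\ref{lem:continuation}(b) gives $b=0$. Thus $F=1$ and $\mu=L_g$.
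\end{proof}

\section{Conjugate points and uniform regularity}
\label{sec:regularity}

Let $f$ be a smooth function with $Xf=0$ on an open subset of $SN$. The commutation relations give $XVf=-Hf$ and $XHf=KVf$. Along each orbit, the function $y=Vf$ therefore satisfies
\begin{equation}
y''+Ky=0,\qquad y'=-Hf.
\label{eq:jacobi}
\end{equation}
In particular, $y\equiv0$ along an orbit only if $df=0$ there. Every covector that annihilates $X$ is the differential of such a local function. Hence, if $\Xi_t\neq0$ is transported by the flow and $\Xi_t(X)=0$, then $\Xi_t(V)$ is a nontrivial solution of the Jacobi equation $y''+Ky=0$.

\begin{lemma}
\label{lem:one-sided}
Let $s\geq0$ be an integer, and let $b\in H^{-s}(SN)$ satisfy $b_k=0$ for $k\leq0$. Let $a$ be smooth, and let $\sigma$ be a real smooth function near $\supp a$ with $V\sigma>0$ on $\supp a$. Then, for every $n$,
\begin{equation}
|\langle b,ae^{i\omega\sigma}\rangle|\leq C_n\,\omega^{-n}\|b\|_{H^{-s}},\qquad\omega\geq1,
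\label{eq:one-sided}
\end{equation}
where $C_n$ does not depend on $b$ or $\omega$. Moreover, $\WF(b)\subset\{\Xi:\Xi(V)\geq0\}$.
\end{lemma}

\begin{proof}
We may assume that $a$ is supported over one chart. Only the negative modes of $ae^{i\omega\sigma}$ contribute to the pairing. The coefficient of $e^{-ik\theta}$, $k\geq1$, is
\[
\frac1{2\pi}\int a(z,\theta)\,e^{i(\omega\sigma(z,\theta)+k\theta)}\,d\theta.
\]
The $\theta$-derivative of the phase is at least $c(\omega+k)$ on $\supp a$. By repeated integration by parts, this coefficient and each of its derivatives on the base are $O((\omega+k)^{-n})$ for every $n$. The sum of the negative modes is thus $O(\omega^{-n})$ in $H^s$ for every $n$, which proves \eqref{eq:one-sided}.

The constants are uniform when $\sigma$ varies in a bounded subset of $C^\infty$ on which $V\sigma\geq c>0$. Taking $\sigma$ linear in local coordinates, we see that the localized Fourier transform of $b$ decays rapidly near every covector with $\Xi(V)<0$.
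\end{proof}

For an open set $U\subset N$, define the Banach space
\begin{equation}
\mathcal E_s(U)=\{b\in H^{-s}(SN):b_k=0\text{ for }k\leq0,\ Xb=0\text{ on }SU\}.
\label{eq:E}
\end{equation}
The equation in \eqref{eq:E} involves only the metric on $U$.

\begin{proposition}
\label{prop:regularity}
Let $O\subset SU$ be open. Suppose that each vector in $O$ is tangent to a geodesic $\gamma:I\to U$, where the open interval $I$ contains two conjugate times. Then restriction to $O$ is a continuous map $\mathcal E_s(U)\to C^\infty(O)$.
\end{proposition}

\begin{proof}
Let $b\in\mathcal E_s(U)$, and suppose that $\WF(b)$ contains a covector based in $O$. In a flow box over $U$, the distribution $b$ does not depend on time. Hence this covector annihilates $X$, and its transport $\Xi_t$ along $\gamma$ stays in $\WF(b)$ for all $t\in I$. Lemma~\ref{lem:one-sided} gives $y(t)=\Xi_t(V)\geq0$ on $I$.

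On the other hand, $y$ is a nontrivial solution of the Jacobi equation. By Sturm's separation theorem, it has a zero in the closed interval between the two conjugate times. This zero is simple, so $y$ changes sign in $I$. This contradiction shows that $b$ is smooth on $O$. The restriction map is continuous by the closed graph theorem.
\end{proof}

\section{Oscillating conformal factors and generic injectivity}
\label{sec:generic}

Fix a reference metric $g_*$. For $g\in\mathcal M$, let $A_g$ be the positive $g_*$-self-adjoint endomorphism of $TM$ with $g(A_gv,A_gv)=g_*(v,v)$. It identifies the two unit tangent bundles and commutes with the rotation of the fibers. In this way, the bundle $SN$, the field $V$, the modes and the Sobolev norms become independent of $g$. The geodesic vector field $X_g$ depends continuously on $g$. For a function $h$ on $M$, formula \eqref{eq:X} gives
\begin{equation}
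X_{e^{2h}g}=e^{-h}\bigl(X_g+(Hh)V\bigr),\qquad Hh(v)=dh(v^\perp),
\label{eq:conformal}
\end{equation}
where $H=[V,X_g]$ and $v^\perp$ is the rotation of $v$ through $\pi/2$.

The next proposition rests on a simple observation. After a pair of conjugate points, an element of $\mathcal H(g)$ is uniformly smooth. If the geodesic then crosses a real, rapidly oscillating conformal factor, the element acquires oscillations of both signs, and Lemma~\ref{lem:one-sided} forbids one of them.

\begin{proposition}
\label{prop:generic}
The set $\{g\in\mathcal C:\mathcal H(g)\neq\{0\}\}$ is meager in $\mathcal M$.
\end{proposition}

\begin{proof}
Choose a sequence $(\varphi_l)$ that is dense in $C^\infty(SN)$. For integers $s\geq0$ and $l\geq1$, let $\mathcal B_{s,l}$ be the set of metrics $g$ for which some $b\in\mathcal H(g)$ satisfies
\begin{equation}
\|b\|_{H^{-s}}\leq1,\qquad|\langle b,\varphi_l\rangle_{g_*}|\geq1.
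\label{eq:normalization}
\end{equation}
Each $\mathcal B_{s,l}$ is closed, by weak compactness of the unit ball of $H^{-s}$. Their union is the set of metrics with $\mathcal H(g)\neq\{0\}$. Since $\mathcal C$ is open, it suffices to show that $\mathcal B_{s,l}\cap\mathcal C$ has empty interior.

Suppose otherwise. By the bumpy metric theorem \cite{Anosov1982}, the metrics with only countably many closed geodesics are dense in $\mathcal M$. Choose such a metric $g$ in the interior of $\mathcal B_{s,l}\cap\mathcal C$. Fix an integer $r\geq s+4$ such that every smooth metric sufficiently $C^r$-close to $g$ lies in $\mathcal B_{s,l}$. We write $X=X_g$.

\medskip
\noindent\textbf{The flow box and the phases.}
The vectors whose geodesics have conjugate points form a nonempty open set. Hence some geodesic $\gamma$ in $M$ has conjugate points and is not closed. Fix $\tau>0$ with $10\tau$ less than the injectivity radius. Choose the origin of time and $T>4\tau$ so that two conjugate times lie in $(-T,-4\tau)$.

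Since $\gamma$ is not closed, its self-intersections on $[-T,5\tau]$ are transversal and finite in number. We may therefore choose distinct $t_1,t_2\in(-\tau,\tau)$ with
\[
\gamma(t_1),\gamma(t_2)\notin\gamma([-T,-2\tau]).
\]
Take Fermi coordinates $(x_1,x_2)$ around the embedded arc $\gamma([-5\tau,5\tau])$, with $\gamma(t)=(t,0)$, and put
\[
q_j=x_2+(x_1-t_j)^2,\qquad j=1,2.
\]
Let $\chi$ be a smooth real function with compact support in this chart. We require that $\chi=1$ near $\gamma(t_1)$ and $\gamma(t_2)$, and that $\supp\chi$ be disjoint from $\gamma([-T,-2\tau])$. Let $U\subset N$ be the preimage of $M\setminus\supp\chi$.

Lift $\gamma$ to $N$, and let $\Sigma\subset SN$ be a small open disc through $\dot\gamma(0)$, transverse to $X$. Flowing $\Sigma$ for $|t|<4\tau$ gives an open set $\Omega$ with coordinates $(p,t)$. In these coordinates $X=\partial_t$, and the Liouville measure is $dp\,dt$ for a smooth positive measure $dp$ on $\Sigma$. We regard $q_j$ and $\chi$ as functions on $\Omega$. If $\Sigma$ is small enough, the following statements hold.
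\begin{enumerate}
\item[(a)] The set $O=\{(p,t)\in\Omega:t<-2\tau\}$ satisfies the hypothesis of Proposition~\ref{prop:regularity}.
\item[(b)] One has $|\partial_t^2q_j|\geq1$ on $\Omega$, and $q_j(p,\cdot)$ has a unique critical point $t_j(p)$. This point lies in $(-\tau,\tau)$, and $\chi=1$ there. Moreover, $t_1(p)\neq t_2(p)$.
\end{enumerate}
Define
\[
Z_j=\{t=t_j(p)\},\qquad\sigma_j(p,t)=q_j(p,t_j(p)).
\]
Then $X\sigma_j=0$, and $d\sigma_j=dq_j\neq0$ on $Z_j$. Since $q_j$ is a function on the base,
\begin{equation}
V\sigma_j=Vq_j=Xq_j=0,\qquad Hq_j\neq0\qquad\text{on }Z_j.
\label{eq:tangency}
\end{equation}
By \eqref{eq:jacobi}, $V\sigma_j$ is a nontrivial solution of the Jacobi equation on each orbit in $\Omega$. These orbits contain no conjugate points, so
\begin{equation}
V\sigma_j\neq0\quad\text{on }\Omega\setminus Z_j.
\label{eq:nonzero}
\end{equation}
After replacing $q_j$ by $-q_j$ if necessary, we have $V\sigma_j>0$ for $t>\tau$.

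\medskip
\noindent\textbf{The perturbed metrics.}
For large $\omega$, set
\begin{equation}
h_\omega=\omega^{-r-1}\chi\,(\cos\omega q_1+\cos\omega q_2),\qquad g_\omega=e^{2h_\omega}g.
\label{eq:perturbation}
\end{equation}
Then $\|h_\omega\|_{C^r}=O(\omega^{-1})$, so $g_\omega\in\mathcal B_{s,l}$. Choose $b_\omega\in\mathcal H(g_\omega)$ satisfying \eqref{eq:normalization}. By \eqref{eq:conformal},
\begin{equation}
Y_\omega b_\omega=0,\qquad Y_\omega=X+(Hh_\omega)V,
\label{eq:transport}
\end{equation}
and $Y_\omega\to X$ in $C^{r-1}$.

Since $h_\omega=0$ on $U$, each $b_\omega$ lies in the unit ball of the fixed space $\mathcal E_s(U)$. By Proposition~\ref{prop:regularity}, the family $(b_\omega)$ is bounded in $C^\infty(O)$. For large $\omega$, the orbits of $Y_\omega$ join any given compact subset of $\Omega$ to a fixed compact part of the section $\{t=-3\tau\}\subset O$. The corresponding projections onto this section are bounded in $C^3$, because $r-1\geq3$. By \eqref{eq:transport}, $b_\omega$ is the pullback of its restriction to the section. Hence it is smooth on the given compact set, with a $C^3$ bound independent of $\omega$.

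Along a sequence $\omega\to\infty$, we may thus assume that
\[
b_\omega\rightharpoonup b\quad\text{in }H^{-s}(SN),\qquad
b_\omega\to b\quad\text{in }C^2_{\mathrm{loc}}(\Omega).
\]
Since $r-2\geq s$, we can pass to the limit in \eqref{eq:transport}. Thus $b\in\mathcal H(g)$, and $b\neq0$ by \eqref{eq:normalization}. As $b$ is smooth on $O$ and $Xb=0$, it is smooth on $\Omega$.

\medskip
\noindent\textbf{The stationary phase computation.}
Fix $j\in\{1,2\}$ and $a\in C_c^\infty(\Sigma)$. Choose $\psi\in C_c^\infty(-3\tau,3\tau)$ equal to one near $[-2\tau,2\tau]$. Testing \eqref{eq:transport} with $a(p)\psi(t)e^{i\omega\sigma_j}$ gives
\begin{equation}
\int_\Omega b_\omega\,a\psi'e^{i\omega\sigma_j}\,dp\,dt
=\int_\Omega(Hh_\omega)(Vb_\omega)\,a\psi\,e^{i\omega\sigma_j}\,dp\,dt.
\label{eq:test}
\end{equation}
The left side is $O(\omega^{-n})$ for every $n$. Indeed, where $t<-2\tau$ the functions $b_\omega$ are bounded in $C^\infty$ and $d\sigma_j\neq0$, so we can integrate by parts. Where $t>2\tau$ we have $V\sigma_j>0$, and \eqref{eq:one-sided} applies.

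Multiplying \eqref{eq:test} by $\omega^r$ and using \eqref{eq:perturbation}, we obtain
\begin{equation}
\sum_{n=1}^2\int_\Omega\chi\,(Hq_n)(Vb_\omega)\,a\psi\,\sin(\omega q_n)\,e^{i\omega\sigma_j}\,dp\,dt=O(\omega^{-1}).
\label{eq:four}
\end{equation}
The left side is a sum of four oscillatory integrals. Their phases are $\sigma_j\pm q_n$, and their amplitudes are bounded in $C^2$. Differentiation in $t$ shows that a critical point of $\sigma_j\pm q_n$ must lie on $Z_n$. If $n\neq j$, then $V(\sigma_j\pm q_n)=V\sigma_j\neq0$ on $Z_n$ by \eqref{eq:nonzero}. Also, $d(\sigma_j+q_j)=2\,dq_j\neq0$ on $Z_j$. Three of the four integrals are therefore $O(\omega^{-1})$.

The remaining phase is $\sigma_j-q_j$. For fixed $p$, it has the single nondegenerate critical point $t_j(p)$, with critical value zero. We apply stationary phase in the variable $t$. Its remainder is bounded by $C\omega^{-1}$ times the $C^2$ norm of the amplitude \cite[Theorem~7.7.5]{Hormander1990}. Thus \eqref{eq:four} becomes
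\[
\omega^{-1/2}\int_\Sigma a(p)
\left[\frac{(Hq_j)(Vb_\omega)}{|\partial_t^2q_j|^{1/2}}\right]_{t=t_j(p)}dp=O(\omega^{-1}).
\]
Multiply by $\omega^{1/2}$ and let $\omega\to\infty$. Since $a$ is arbitrary, \eqref{eq:tangency} yields
\[
Vb=0\quad\text{on }Z_1\cup Z_2.
\]

On each orbit in $\Omega$, the function $Vb$ solves the Jacobi equation and vanishes at two distinct times, which are not conjugate. Hence $Vb\equiv0$, and \eqref{eq:jacobi} gives $db=0$ on $\Omega$. Lemma~\ref{lem:continuation}(a) now gives $b=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
Let $\mathcal R_1$ be the complement of the meager set in Proposition~\ref{prop:generic}. For $g\in\mathcal R_1\cap\mathcal C$, Lemma~\ref{lem:reduction} gives \eqref{eq:injective}.

Suppose that $\phi_j^2\,m_g$ converges weakly. By (ii) and (iii), all quantum limits of subsequences are even and invariant, and they have the same projection. They coincide by \eqref{eq:injective}, so the whole sequence converges by (i). Finally, $L_g$ is even and invariant, and $\pi_*L_g=m_g$. The last assertion follows from \eqref{eq:injective} as well.
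\end{proof}

\section{Minimax levels and the Weyl law}
\label{sec:minimax}

In this section, $g$ is fixed and all integrals are taken with respect to $m_g$. Let $W\subset C^\infty(M)$ be a space of real functions with mean zero, of finite dimension $d$. Let $P$ be the orthogonal projection of $L^2$ onto $W$, extended by continuity to $L^1$. On
\[
\mathcal S=\Bigl\{u\in H^1(M):\int u^2=1\Bigr\}
\]
we have $\|P(u^2)\|_\infty\leq C_W$ for some constant $C_W>0$. Put $\varepsilon_0=1/(2C_W)$. For $0\leq\varepsilon\leq\varepsilon_0$, define
\begin{equation}
\mathcal D(u)=\int P(u^2)\,u^2=\|P(u^2)\|_2^2,\qquad
\Psi_\varepsilon(u)=\frac{\int|\nabla u|^2}{1+\varepsilon\mathcal D(u)}.
\label{eq:Psi}
\end{equation}
Thus $0\leq\varepsilon\mathcal D\leq1/2$ on $\mathcal S$. The Dirichlet integral is conformally invariant, so $\Psi_\varepsilon(u)$ is the Rayleigh quotient of $u$ for the metric $(1+\varepsilon P(u^2))g$. This metric has the same area $|M|$ as $g$.

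For a compact symmetric set $B\subset\mathcal S$, let $\gen B$ be the least $n$ for which there is an odd continuous map $B\to\mathbb R^n\setminus\{0\}$. The minimax levels are
\begin{equation}
c_j(\varepsilon)=\inf_{\gen B\geq j}\ \max_{u\in B}\Psi_\varepsilon(u).
\label{eq:levels}
\end{equation}
They are nonincreasing in $\varepsilon$. To bound them from below, we impose linear conditions on $u$ that depend on an even function of $u$. This device appears, with an adaptive partition of an interval, in the work of Chen and Zhang \cite[Proposition~4.2]{ChenZhang2026}. Here we use spectral subspaces, which give the exact constant.

\begin{proposition}
\label{prop:weyl}
For every $\varepsilon\in[0,\varepsilon_0]$,
\begin{equation}
\lim_{j\to\infty}\frac{c_j(\varepsilon)}{j}=\frac{4\pi}{|M|}.
\label{eq:weyl}
\end{equation}
\end{proposition}

\begin{proof}
The unit sphere in the span of the first $j$ eigenfunctions of $g$ has genus $j$, by the Borsuk--Ulam theorem. Hence $c_j(\varepsilon)$ is at most the $j$-th eigenvalue of $g$. Weyl's law gives the upper bound.

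For the lower bound, let $\mathcal W=\{w\in W:\|w\|_\infty\leq1/2\}$. Write
\[
T_w=-(1+w)^{-1}\Delta_g
\]
for the nonnegative Laplacian of $(1+w)g$. Let $E_w$ be the span of its eigenfunctions with eigenvalue at most $\Lambda$, and set
\[
n_w(\Lambda)=\dim E_w,\qquad n(\Lambda)=\max_{w\in\mathcal W}n_w(\Lambda).
\]
If $w,w'\in\mathcal W$ and $\|w-w'\|_\infty\leq\delta$, comparison of Rayleigh quotients gives $n_w(\Lambda)\leq n_{w'}((1+2\delta)\Lambda)$. Applying Weyl's law on a finite $\delta$-net of $\mathcal W$ and letting $\delta\to0$, we find
\begin{equation}
n(\Lambda)=\Bigl(\frac{|M|}{4\pi}+o(1)\Bigr)\Lambda.
\label{eq:uniform-weyl}
\end{equation}

Fix $\Lambda>0$ and write $n=n(\Lambda)$. We claim that some continuous linear map $\ell:L^2\to\mathbb R^{n+d}$ is injective on every $E_w$, $w\in\mathcal W$.

Given $w_0\in\mathcal W$, choose a contour that encloses exactly those eigenvalues of $T_{w_0}$ that are at most $\Lambda$. For $w$ near $w_0$, the associated Riesz projection of $T_w$ depends smoothly on $w$. Its rank is at most $n$, and its range contains $E_w$. Thus $\mathcal W$ is covered by finitely many closed balls $\mathcal W_\alpha\subset W$, each carrying linearly independent functions $e_{\alpha,1}(w),\dots,e_{\alpha,n_\alpha}(w)$ with $n_\alpha\leq n$. These depend smoothly on $w$ near $\mathcal W_\alpha$, and their span contains $E_w$. The maps
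\[
F_\alpha:\mathcal W_\alpha\times\mathbb S^{n_\alpha-1}\to L^2\setminus\{0\},\qquad
F_\alpha(w,y)=\sum_iy_i\,e_{\alpha,i}(w),
\]
have compact images. Choose a projection $\Pi$ of finite rank that does not vanish on these images. Let $G$ range over the linear maps from the range of $\Pi$ to $\mathbb R^{n+d}$. The map $(G,w,y)\mapsto G\Pi F_\alpha(w,y)$ is a submersion, while $(w,y)$ ranges over a manifold of dimension less than $n+d$. By Sard's theorem, for almost every $G$ none of the maps $G\Pi F_\alpha$ has a zero. Then $\ell=G\Pi$ has the required property.

Let $\beta(t)=\max\{\Lambda-t,0\}$ for $t\geq0$, and define
\[
w(u)=\varepsilon P(u^2)\in\mathcal W,\qquad
\Theta(u)=\beta(T_{w(u)})\,u\in E_{w(u)}.
\]
The operator $(1+w)^{1/2}T_w(1+w)^{-1/2}$ is self-adjoint on $L^2(m_g)$, and its resolvent is norm continuous in $w$. Hence $\Theta:\mathcal S\to L^2$ is continuous. It is odd, because $w(-u)=w(u)$.

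If $\gen B>n+d$, then $\ell\circ\Theta$ vanishes at some $u\in B$. By the choice of $\ell$, we have $\Theta(u)=0$. Thus $u$ is orthogonal, for the metric $(1+w(u))g$, to all eigenfunctions with eigenvalue less than $\Lambda$. Its Rayleigh quotient $\Psi_\varepsilon(u)$ is then at least $\Lambda$. We have proved that
\[
c_j(\varepsilon)\geq\Lambda\qquad\text{whenever }j>n(\Lambda)+d.
\]
Together with \eqref{eq:uniform-weyl}, this gives the lower bound.
\end{proof}

\begin{lemma}
\label{lem:critical}
The functional $\Psi_\varepsilon$ is smooth and even on $\mathcal S$, and it satisfies the Palais--Smale condition. A critical point $u$ at level $c$ solves
\begin{equation}
-\Delta_gu=\lambda(1+w)u,\qquad
\lambda=c\,(1-\varepsilon\mathcal D(u)),\qquad
w=\frac{2\varepsilon P(u^2)}{1-\varepsilon\mathcal D(u)}.
\label{eq:EL}
\end{equation}
\end{lemma}

\begin{proof}
Smoothness and evenness are clear from \eqref{eq:Psi}. Since $\mathcal D'(u)[v]=4\int P(u^2)uv$, a critical point satisfies
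\[
-\Delta_gu-2\varepsilon c\,P(u^2)u=\lambda u
\]
for some multiplier $\lambda$. Pairing with $u$ gives $\lambda=c(1+\varepsilon\mathcal D(u))-2\varepsilon c\,\mathcal D(u)$, which proves \eqref{eq:EL}.

A Palais--Smale sequence $(u_n)$ is bounded in $H^1$, since $\int|\nabla u|^2\leq\frac32\Psi_\varepsilon(u)$. It satisfies the same equation, with bounded coefficients, up to an error tending to zero in $H^{-1}$. By Rellich's theorem, $(1-\Delta_g)u_n$ has a subsequence converging in $H^{-1}$. Along this subsequence, $u_n$ converges in $H^1$.
\end{proof}

The limit in \eqref{eq:weyl} does not depend on $\varepsilon$. We now use this fact to find critical points at which $\mathcal D$ is small.

\begin{proposition}
\label{prop:balanced}
There are $w_j\in W$ and $u_j\in\mathcal S$ such that $u_j$ is an eigenfunction of $(1+w_j)g$ with eigenvalue $\lambda_j$, and
\begin{equation}
w_j\to0,\qquad P(u_j^2)\to0,\qquad\lambda_j\to\infty.
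\label{eq:balanced}
\end{equation}
\end{proposition}

\begin{proof}
For large $j$, set
\[
\delta_j=\frac1{\varepsilon_0}\log\frac{c_j(0)}{c_j(\varepsilon_0)}+\frac1j.
\]
Proposition~\ref{prop:weyl} gives $\delta_j\to0$. The function $\log c_j$ is nonincreasing, so there is $\varepsilon\in(0,\varepsilon_0)$ at which $c_j$ is differentiable and $-c_j'(\varepsilon)<\delta_jc_j(\varepsilon)$. Write $c=c_j(\varepsilon)$ and $\delta=\delta_j$. We claim that $\Psi_\varepsilon$ has a critical point at level $c$ with $\mathcal D\leq3\delta$.

Otherwise, the open symmetric set $\mathcal N=\{\mathcal D>3\delta\}$ contains all critical points at this level. The equivariant deformation lemma \cite[Chapter~II, Theorem~3.11]{Struwe2008} provides $\alpha>0$ and an odd homeomorphism $\Phi$ of $\mathcal S$ such that
\[
\Psi_\varepsilon\circ\Phi\leq\Psi_\varepsilon,\qquad
\Phi\bigl(\{\Psi_\varepsilon<c+\alpha\}\setminus\mathcal N\bigr)\subset\{\Psi_\varepsilon<c-\alpha\}.
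\]
Choose $h\in(0,\varepsilon)$ so small that $c\delta h<\alpha$, $2\delta h<1$ and $c_j(\varepsilon-h)<c(1+\delta h)$. Take a compact symmetric $B$ with $\gen B\geq j$ and $\max_B\Psi_{\varepsilon-h}<c(1+\delta h)$. By \eqref{eq:Psi},
\[
\Psi_\varepsilon=\Bigl(1-\frac{h\mathcal D}{1+\varepsilon\mathcal D}\Bigr)\Psi_{\varepsilon-h}
\leq\Bigl(1-\frac23h\mathcal D\Bigr)\Psi_{\varepsilon-h}.
\]
Hence $\Psi_\varepsilon<c+\alpha$ on $B$, and
\[
\Psi_\varepsilon\leq c(1+\delta h)(1-2\delta h)<c\qquad\text{on }B\cap\mathcal N.
\]
It follows that $\max_{\Phi(B)}\Psi_\varepsilon<c$. Since $\gen\Phi(B)\geq j$, this contradicts \eqref{eq:levels} and proves the claim.

Let $u_j$ be this critical point, and define $\lambda_j$ and $w_j$ by \eqref{eq:EL}. Then $\|P(u_j^2)\|_2^2\leq3\delta_j$, so $P(u_j^2)\to0$ and $w_j\to0$. Finally, $\lambda_j\geq c_j(\varepsilon_0)/2\to\infty$.
\end{proof}

\section{Simple eigenvalues and the Liouville limit}
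\label{sec:simple}

The eigenvalues in Proposition~\ref{prop:balanced} may be multiple. Generic simplicity \cite{Uhlenbeck1976} is not enough for our purpose, because a prescribed eigenfunction must survive the splitting.

\begin{lemma}
\label{lem:simple}
Let $u$ be a real eigenfunction of $g$ with eigenvalue $\lambda>0$. There are metrics arbitrarily close to $g$ in $\mathcal M$ for which $\lambda$ is a simple eigenvalue, with an eigenfunction arbitrarily close to $u$ in $L^2$.
\end{lemma}

\begin{proof}
Let $E$ be the eigenspace. By induction, it suffices to lower its dimension $n\geq2$ by a small perturbation of $(g,u)$ that keeps $\lambda$ fixed. Normalize $u$, and choose an orthonormal basis $\phi_1=u,\phi_2,\dots,\phi_n$ of $E$.

By unique continuation, a nonzero element of $E$ cannot vanish on an open set. Hence $u\phi_1,\dots,u\phi_n$ are linearly independent. Choose smooth functions $w_1,\dots,w_n$ with $\int w_iu\phi_j\,dm_g=\delta_{ij}$.

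Some product $\phi_i\phi_j$ lies outside $uE$. Otherwise, the quotients $\phi/u$, $\phi\in E$, would form a finite-dimensional algebra of functions on $\{u\neq0\}$. Then $\phi_2/u$ would satisfy a polynomial equation and would be locally constant. This contradicts unique continuation. We may therefore choose a smooth $w_0$ such that
\begin{equation}
\int w_0u\phi_j\,dm_g=0\ \text{ for all }j,\qquad
\int w_0\phi_i\phi_j\,dm_g\neq0\ \text{ for some }i,j.
\label{eq:w0}
\end{equation}

For $t\in\mathbb R$, $a\in\mathbb R^n$ and $v\in H^2\cap E^\perp$, consider the equation
\begin{equation}
-\Delta_g(u+v)=\lambda\Bigl(1+tw_0+\sum_{i=1}^na_iw_i\Bigr)(u+v).
\label{eq:IFT}
\end{equation}
Its linearization in $(a,v)$ at the origin is $(a,v)\mapsto(-\Delta_g-\lambda)v-\lambda\sum a_iw_iu$. This is an isomorphism onto $L^2$, by the choice of the $w_i$. The implicit function theorem gives a smooth curve of solutions $(a(t),v(t))$ through the origin. Differentiating \eqref{eq:IFT} at $t=0$ and projecting onto $E$ gives $a'(0)=0$, by \eqref{eq:w0}. Hence $u+v(t)$ is an eigenfunction with eigenvalue $\lambda$ for the metric $(1+w(t))g$, where
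\[
w(t)=tw_0+\sum_ia_i(t)w_i=tw_0+O(t^2)\quad\text{in }C^\infty(M).
\]

Suppose that $\lambda$ has multiplicity at least $n$ along a sequence $t\to0$, $t\neq0$. After passing to a subsequence, there are $n$ orthonormal eigenfunctions $\psi_{i,t}$ that converge in $L^2$ to a basis $(\psi_i)$ of $E$. Pairing their equations with $\phi_j$ gives $\int w(t)\psi_{i,t}\phi_j\,dm_g=0$. Dividing by $t$ and passing to the limit, we obtain $\int w_0\psi_i\phi_j\,dm_g=0$ for all $i,j$. This contradicts \eqref{eq:w0}. Thus the multiplicity is less than $n$ for all small $t\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose smooth functions $f_1,f_2,\dots$ that are dense in $C(M)$. Let $\mathcal O_l$ be the set of metrics $g$ having a simple eigenvalue $\lambda>l$ whose normalized eigenfunction $\phi$ satisfies
\begin{equation}
\Bigl|\int f_i\phi^2\,dm_g-\int f_i\,dm_g\Bigr|<\frac1l,\qquad1\leq i\leq l.
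\label{eq:open}
\end{equation}
A simple eigenvalue and its eigenspace depend continuously on the metric, so $\mathcal O_l$ is open.

To prove that it is dense, fix $g$. Apply Proposition~\ref{prop:balanced} to the span $W$ of the functions $f_i-\int f_i\,dm_g$, $i\leq l$. Since $W$ has finite dimension, $g_j=(1+w_j)g$ converges to $g$ in $\mathcal M$. Moreover, $m_{g_j}=(1+w_j)m_g$, and \eqref{eq:balanced} gives
\[
\int f_iu_j^2\,dm_g\longrightarrow\int f_i\,dm_g,\qquad1\leq i\leq l.
\]
For large $j$, we therefore have $\lambda_j>l$, and the normalization of $u_j$ satisfies \eqref{eq:open} for the metric $g_j$. By Lemma~\ref{lem:simple}, $g_j$ lies in the closure of $\mathcal O_l$. Hence so does $g$.

Set
\[
\mathcal R=\mathcal R_1\cap\bigcap_{l\geq1}\mathcal O_l.
\]
Every $g\in\mathcal R$ has solutions of \eqref{eq:eigen} with $\lambda_l\to\infty$ and $\phi_l^2\,m_g\rightharpoonup m_g$. By (i)--(iii), a subsequence has an even invariant quantum limit $\mu$ with $\pi_*\mu=m_g$. If $g\in\mathcal C$, Theorem~\ref{thm:projection} gives $\mu=L_g$. If $g\in\mathcal P$, the same conclusion follows from Proposition~\ref{prop:component}.

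It remains to consider $\chi(M)\geq0$. A surface without conjugate points is covered by the plane, so $\mathcal C=\mathcal M$ on the sphere and the projective plane. By Hopf's theorem \cite{Hopf1948}, a metric without conjugate points on the torus or the Klein bottle is flat. Flat metrics form a closed nowhere dense set. In all four cases, $\mathcal R\cap\mathcal C$ is residual in $\mathcal M$.
\end{proof}

\begin{thebibliography}{99}
\raggedright

\bibitem{Anosov1982}
D. V. Anosov, On generic properties of closed geodesics, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 675--709.

\bibitem{BLP2024}
J. Bohr, T. Lefeuvre and G. P. Paternain, Invariant distributions and the transport twistor space of closed surfaces, J. Lond. Math. Soc. 109 (2024), e12894.

\bibitem{ChatterjeeGalkowski2018}
S. Chatterjee and J. Galkowski, Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic, J. Spectr. Theory 8 (2018), 909--947.

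\bibitem{ChenZhang2026}
W. Chen and L. Zhang, Minimax growth and Morse indices for the critical Choquard equation on the sphere, arXiv:2611.20709.

\bibitem{CdV1985}
Y. Colin de Verdi\`ere, Ergodicit\'e et fonctions propres du laplacien, Comm. Math. Phys. 102 (1985), 497--502.

\bibitem{ElSoufiIlias2008}
A. El Soufi and S. Ilias, Laplacian eigenvalue functionals and metric deformations on compact manifolds, J. Geom. Phys. 58 (2008), 89--104.

\bibitem{Gomes2018}
S. Gomes, KAM Hamiltonians are not quantum ergodic, arXiv:1811.07718.

\bibitem{GomesHassell2022}
S. Gomes and A. Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems, J. Eur. Math. Soc. 24 (2022), 1769--1790.

\bibitem{GuilleminKazhdan1980}
V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, Topology 19 (1980), 301--312.

\bibitem{Han2026}
X. Han, Invariant measures with uniform projection on surfaces and billiards, arXiv:2611.18817.

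\bibitem{Hopf1948}
E. Hopf, Closed surfaces without conjugate points, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 47--51.

\bibitem{Hormander1990}
L. H\"ormander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, Berlin, 1990.

\bibitem{Irie2021}
K. Irie, Equidistributed periodic orbits of $C^\infty$-generic three-dimensional Reeb flows, J. Symplectic Geom. 19 (2021), 531--566.

\bibitem{MarklofRudnick2012}
J. Marklof and Z. Rudnick, Almost all eigenfunctions of a rational polygon are uniformly distributed, J. Spectr. Theory 2 (2012), 107--113.

\bibitem{MNS2019}
F. C. Marques, A. Neves and A. Song, Equidistribution of minimal hypersurfaces for generic metrics, Invent. Math. 216 (2019), 421--443.

\bibitem{PSU2014}
G. P. Paternain, M. Salo and G. Uhlmann, Spectral rigidity and invariant distributions on Anosov surfaces, J. Differential Geom. 98 (2014), 147--181.

\bibitem{Pesin1977}
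Ya. B. Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, Russian Math. Surveys 32 (1977), no.~4, 55--114.

\bibitem{Riviere2013}
G. Rivi\`ere, Remarks on quantum ergodicity, J. Mod. Dyn. 7 (2013), 119--133.

\bibitem{Rudin1987}
W. Rudin, Real and Complex Analysis, 3rd ed., McGraw--Hill, New York, 1987.

\bibitem{Ruggiero1991}
R. O. Ruggiero, On the creation of conjugate points, Math. Z. 208 (1991), 41--55.

\bibitem{Shnirelman1974}
A. I. Shnirelman, Ergodic properties of eigenfunctions, Uspekhi Mat. Nauk 29 (1974), no.~6, 181--182.

\bibitem{Struwe2008}
M. Struwe, Variational Methods, 4th ed., Springer, Berlin, 2008.

\bibitem{Uhlenbeck1976}
K. Uhlenbeck, Generic properties of eigenfunctions, Amer. J. Math. 98 (1976), 1059--1078.

\bibitem{Zelditch1987}
S. Zelditch, Uniform distribution of eigenfunctions on compact hyperbolic surfaces, Duke Math. J. 55 (1987), 919--941.

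\bibitem{Zelditch1992}
S. Zelditch, Quantum ergodicity on the sphere, Comm. Math. Phys. 146 (1992), 61--71.

\bibitem{Zelditch2010}
S. Zelditch, Recent developments in mathematical quantum chaos, in Current Developments in Mathematics 2009, International Press, Somerville, MA, 2010, pp.~115--204.

\bibitem{Zworski2012}
M. Zworski, Semiclassical Analysis, Graduate Studies in Mathematics, vol.~138, American Mathematical Society, Providence, RI, 2012.

\end{thebibliography}
\end{document}
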